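\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{example}{Example}
\numberwithin{equation}{section}
\def\CC{\mathbb{C}}\def\ZZ{\mathbb{Z}}\def\HH{\mathbb{H}}\def\II{\mathbb{I}}\def\PP{\mathbb{P}}
\def\cA{\mathcal{A}}\def\cB{\mathcal{B}}\def\cC{\mathcal{C}}\def\cD{\mathcal{D}}\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}\def\cL{\mathcal{L}}\def\cM{\mathcal{M}}\def\cN{\mathcal{N}}\def\cO{\mathcal{O}}
\def\cP{\mathcal{P}}\def\cU{\mathcal{U}}\def\cW{\mathcal{W}}
\def\fg{\mathfrak{g}}\def\fl{\mathfrak{l}}\def\fm{\mathfrak{m}}\def\fu{\mathfrak{u}}
\def\fgl{\mathfrak{gl}}\def\fsl{\mathfrak{sl}}\def\fso{\mathfrak{so}}
\def\bV{\mathbf{V}}\def\bN{\mathbf{N}}\def\bh{\mathbf{h}}\def\bm{\mathbf{m}}\def\bv{\mathbf{v}}
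\def\sfs{\mathsf{s}}\def\vep{\varepsilon}\def\half{\tfrac12}
\def\ch{\mathrm{ch}}\def\End{\mathrm{End}}\def\Hom{\mathrm{Hom}}\def\Ind{\mathrm{Ind}}
\def\sgn{\mathrm{sgn}}\def\tr{\mathrm{tr}}
\def\pp{{+}{+}}\def\pn{{+}{-}}\def\np{{-}{+}}\def\nn{{-}{-}}

\title{Schur-Weyl duality and the irreducible characters\\ of affine Hecke algebras of type $C$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify the irreducible representations of the affine Hecke algebra of type $C_k$ with parameters $t,t_0,t_k$, and compute their characters, assuming only that $t$ is not a root of unity. This includes the values $t_0=-t^m$ and $t_k=-t^m$ that are left out of Kato's classification. The tool is an exact two boundary Schur-Weyl functor, defined on Borel-equivariant $\cD$-modules on a product of two Grassmannians. It takes simple objects to irreducible modules or to zero, and every irreducible module arises exactly once. The surviving objects are indexed by explicit diagrams, and the characters are given by Lusztig's canonical basis of finite type $D$.

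\smallskip
\emph{AMS 2020 subject classifications:} 20C08 (17B10, 17B37, 14F10, 05E10)
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Let $H_k$ be the affine Hecke algebra of type $C_k$ over $\CC$, with parameters $t,t_0,t_k$. In this paper we use Schur-Weyl duality to classify the irreducible $H_k$-modules and to compute their characters. We assume that $t$ is not a root of unity and put no condition on $t_0$ and $t_k$.

For equal parameters the classification is due to Kazhdan and Lusztig \cite{KL}. For positive parameters one can pass to graded Hecke algebras \cite{Lu1} or use harmonic analysis \cite{OS}. Kato \cite{Kt} realized $H_k$ geometrically for all parameters. He obtained an explicit classification, with character formulas, when neither $-t_0$ nor $-t_k$ is of the form $t^m$ with $|m|<k$, and in some further cases. At the excluded parameters his orbits need not match the irreducible modules, as an example in the introduction of \cite{Kt} shows. Varagnolo and Vasserot \cite{VV} matched the irreducible modules with the canonical basis of a module introduced by Enomoto and Kashiwara \cite{EK}, provided that $\pm1$ are not eigenvalues of the Bernstein generators. Prze\'zdziecki \cite{Pr} gives an explicit classification in that setting when the boundary parameters do not interact with the eigenvalues, and leaves the general case as a problem. For the Temperley-Lieb quotient a conjectural algorithm is proposed in \cite{BDDMP}.

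In type A, every irreducible module and its character can be obtained from category $\cO$ \cite{AS,Su,OR}. Functors to Hecke algebras of type C have been built from symmetric pairs \cite{EFM,JM,CT} and from tensor spaces with two boundaries. The latter are closest to our work. Daugherty \cite{Da} and Daugherty and Ram \cite{DR} let $H_k$ and its degenerate version act on $M\otimes N\otimes V^{\otimes k}$, where $M$ and $N$ are finite-dimensional with rectangular highest weights. There $-t_0$ and $-t_k$ are both powers of $t$, and only calibrated modules appear. The introduction of \cite{DR} asks for an extension to $M$ and $N$ in category $\cO$.

Our construction runs as follows. Every block of $H_k$ is equivalent to a tensor product of integral blocks of degenerate two boundary Hecke algebras $\HH_k$. Let $V=\CC^n$, let $X$ be a product of two Grassmannians of $V$, and let $\cL$ be a line bundle on $X$. For a Borel-equivariant $\cD_X$-module $\cM$ and a dominant Verma module $M(\lambda)$,
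$$F_\lambda(\cM)=\Hom_{\fgl_n}\big(M(\lambda),\,H^0(X,\cL\otimes\cM)\otimes V^{\otimes k}\big)\qquad\hbox{is an $\HH_k$-module.}$$
If $\cM$ is an external tensor product then its sections have the form $M\otimes N$ with $M,N\in\cO$. The other $\cD$-modules are needed too (Example \ref{ex:one}). The simple objects $\cM_\sigma$ are indexed by diagrams $\sigma$ of arcs and letters on $n$ points. For a suitable choice of $X$, $\cL$ and $\lambda$ we prove that
$$\begin{matrix}\{\hbox{admissible diagrams}\}&\longrightarrow&\{\hbox{irreducible modules in the block}\}\\ \sigma&\longmapsto&F_\lambda(\cM_\sigma)\end{matrix}\qquad\hbox{is a bijection,}$$
where admissibility is given by three elementary conditions, and that
$$\ch\,F_\lambda(\cM_\sigma)=\pm\sum_\tau p_{\tau\sigma}\,\ch(E_\tau).$$
Here the integers $p_{\tau\sigma}$ are the coefficients of the canonical basis of type $D_{n+2}$ in a PBW basis $\{E_\tau\}$, and $\ch(E_\tau)$ is an explicit sum of matrix coefficients of free fermions.

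Section 2 contains the reduction to integral blocks. In Section 3 we show that $F_\lambda$ is exact and takes simple objects to irreducible modules or zero (Theorem \ref{thm:functor}). In Section 4 we compute the character of $F_\lambda(\cM)$ for every $\cM$ (Theorem \ref{thm:char}). Section 5 decides which simple objects survive and proves the main result, Theorem \ref{thm:main}. Corollary \ref{cor:main} restates it for $H_k$.

We do not treat roots of unity. Also, our tensor space carries an action of $\fgl_n$ rather than $U_q\fgl_n$, and the results reach $H_k$ through the equivalences of Section 2.

\section{The two boundary Hecke algebra and its degeneration}

Here we recall the two algebras and compare their blocks. The group $\cW_0$ of signed permutations is generated by the sign change $s_0$ of the first coordinate and the transpositions $s_1,\dots,s_{k-1}$.

\subsection{The algebra $H_k$}

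Fix $t^{\frac12},t_0^{\frac12},t_k^{\frac12}\in\CC^\times$ with $t$ not a root of unity, and put
$$\xi_1=-t_0^{\frac12}t_k^{-\frac12}\qquad\hbox{and}\qquad \xi_2=t_0^{\frac12}t_k^{\frac12}.$$
We use the Bernstein presentation of $H_k$ in \cite[\S2.2]{DR}. The faithful polynomial representation identifies $H_k$ with the subalgebra of $\CC(W_1,\dots,W_k)\rtimes\cW_0$ generated by $W_1^{\pm1},\dots,W_k^{\pm1}$ and
\begin{equation}\label{eq:T}
T_0=t_0^{\frac12}-t_0^{-\frac12}\frac{(W_1-\xi_1)(W_1-\xi_2)}{W_1^2-1}(1-s_0),\qquad
T_i=t^{\frac12}+\frac{t^{\frac12}W_i-t^{-\frac12}W_{i+1}}{W_{i+1}-W_i}(1-s_i),
\end{equation}
for $1\le i<k$. The $T_i$ satisfy the braid relations of type $C_k$, and the $T_w$, $w\in\cW_0$, form a basis of $H_k$ over the Laurent polynomials \cite{Lu1}.

Modules over Hecke algebras are taken to be finite-dimensional; irreducible ones always are. A module $M$ is the sum of its generalized eigenspaces $M_\nu^{\mathrm{gen}}$ for $(W_1,\dots,W_k)$. Its \emph{character} is $\ch\,M=\sum_\nu\dim(M_\nu^{\mathrm{gen}})[\nu]$. The \emph{block of $\gamma$} is the category of modules all of whose weights $\nu$ lie in $\cW_0\gamma$. Every irreducible module lies in a block.

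\subsection{The algebra $\HH_k$}

For $r_1,r_2\in\CC$ put $r=(r',r'')=(r_1+r_2,\,r_2-r_1)$. Let $\HH_k=\HH_k(r_1,r_2)$ be generated by the symmetric group $S_k$, with transpositions $\sfs_{ij}$, and elements $x_1,\dots,x_k$, $y_1,\dots,y_k$. The relations are that $S_k$ permutes the $x_i$ and the $y_i$ by conjugation, and
\begin{equation}\label{eq:rel}
x_i^2=(r'/2)^2,\quad y_i^2=(r''/2)^2,\quad [x_i,y_j]=[x_i,x_j+\sfs_{ij}]=[y_i,y_j+\sfs_{ij}]=0\quad(i\ne j).
\end{equation}
This is a form of the degenerate two boundary Hecke algebra of \cite{Da}. Put $w_i=x_i+y_i+\sum_{j<i}\sfs_{ji}$.

\begin{prop}\label{prop:poly}
There is an embedding $\HH_k\to\CC(w_1,\dots,w_k)\rtimes\cW_0$ with $w_i\mapsto w_i$ and
\begin{equation}\label{eq:deg}
y_1\mapsto\frac{r''}2+\frac{(w_1+r_1)(w_1-r_2)}{2w_1}(1-s_0),\qquad
\sfs_{i,i+1}\mapsto1+\frac{w_i+1-w_{i+1}}{w_{i+1}-w_i}(1-s_i).
\end{equation}
The algebra $\HH_k$ is free over $\CC[w]=\CC[w_1,\dots,w_k]$, and $\CC[w]^{\cW_0}$ is central.
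\end{prop}

\begin{proof}
The operators $\sfs_{i,i+1}$ and $w_i$ give the polynomial representation of the graded Hecke algebra of type A. The operators $y_1$ and $x_1=w_1-y_1$ commute with $w_j$ and $\sfs_{j,j+1}$ for $j\ge2$, so $x_j$ and $y_j$ are defined by conjugation. Direct calculation gives $y_1^2=(r''/2)^2$ and $y_1w_1+w_1y_1=w_1^2-r_1r_2$, hence $x_1^2=(r'/2)^2$.

In \eqref{eq:T} substitute $t^{\frac12}=e^{\hbar/2}$, $W_i=-e^{\hbar w_i}$, $t_0^{\frac12}=-\sqrt{-1}\,e^{\hbar r''/2}$ and $t_k^{\frac12}=-\sqrt{-1}\,e^{\hbar r'/2}$. Modulo $\hbar^2$,
$$t_0^{-\frac12}T_0=1+\hbar(y_1-r''/2),\qquad t_0^{-\frac12}T_1T_0T_1=1+\hbar(y_2+\sfs_{12}-r''/2).$$
These two elements commute, so $[y_1,y_2+\sfs_{12}]=0$. Since $x_1$ and $y_1$ commute with $w_2=x_2+y_2+\sfs_{12}$, we get in turn $[y_1,x_2]=0$, $[x_1,y_2]=0$ and $[x_1,x_2+\sfs_{12}]=0$. So the homomorphism exists.

Filter $\HH_k$ by degree in the $x_i$ and $y_i$. In the associated graded algebra, generators with different indices commute, $y_i^2=0$ and $y_iw_i=w_i^2-w_iy_i$. So $\HH_k$ is spanned by the ordered monomials in the $w_i$ times the $2^kk!$ elements $y_1^{e_1}\cdots y_k^{e_k}\pi$, with $e_i\in\{0,1\}$ and $\pi\in S_k$. The image of $\HH_k$ has rank $2^kk!$ over $\CC[w]$ by \eqref{eq:deg}. Hence these spanning elements have linearly independent images, which proves the proposition.
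\end{proof}

Characters and blocks of $\HH_k$ are defined using $(w_1,\dots,w_k)$. Call $(r_1,r_2,\gamma)$ \emph{integral} if $0\le r_1\le r_2$ and the numbers $r_1,r_2,\gamma_1,\dots,\gamma_k$ are all in $\ZZ$ or all in $\half+\ZZ$.

\subsection{Reduction to integral blocks}

A \emph{class} is a subset of $\CC^\times$ of the form $I=\xi t^\ZZ\cup\xi^{-1}t^\ZZ$. Note that $\xi_1$ and $\xi_2$ lie in one class exactly when $-t_0$ or $-t_k$ is a power of $t$.

Suppose that $\gamma_1,\dots,\gamma_k$ lie in one class $I$. We define a function $\log$ on those of the numbers $\gamma_i^{\pm1},\xi_j^{\pm1}$ that lie in $I$. If $\xi^2\in t^\ZZ$, the elements of $I$ are $\pm t^m$ with a fixed sign and with $m$ in a fixed coset of $\ZZ$ in $\half\ZZ$, and we put $\log(\pm t^m)=m$. Otherwise we put $\log((\xi t^m)^{\pm1})=\pm(m_0+m)$ for a large integer $m_0$. In both cases $\log$ is injective, $\log x^{-1}=-\log x$, and $x=ty$ if and only if $\log x=\log y+1$.

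Let $\rho_j=\log\xi_j$ if $\xi_j\in I$. Otherwise let $\rho_j$ be any element of $\log\gamma_1+\ZZ$ different from all $\pm\log\gamma_i$. Let $r_1\le r_2$ be $|\rho_1|,|\rho_2|$ in increasing order. Then $(r_1,r_2,\log\gamma)$ is integral. The next result is a variant of the reduction theorems of \cite{Lu1} and \cite[\S3]{Kt}.

\begin{prop}\label{prop:red}
\begin{enumerate}[(a)]
\item Let $\gamma^{(1)},\dots,\gamma^{(m)}$, of lengths $k_1,\dots,k_m$, be the subsequences of $\gamma$ lying in the various classes. The block of $\gamma$ for $H_k$ is equivalent to the block of $(\gamma^{(1)},\dots,\gamma^{(m)})$ for $H_{k_1}\otimes\cdots\otimes H_{k_m}$, with the same parameters in each factor. The character of an $H_k$-module is obtained from that of the corresponding module by summing over all shuffles of the $m$ subsequences.
\item If $\gamma$ lies in one class, the block of $\gamma$ for $H_k$ is equivalent to the block of $\log\gamma$ for $\HH_k(r_1,r_2)$. The equivalence takes weight $\nu$ to weight $\log\nu$.
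\end{enumerate}
\end{prop}

\begin{proof}
Let $\hat R$ be the product of the completed local rings at the points of $\cW_0\gamma$, with idempotents $e_\nu$. The block consists of the modules over $\hat H=\hat R\otimes_{\CC[W^{\pm1}]}H_k$. This is the subalgebra of $\mathrm{Frac}(\hat R)\rtimes\cW_0$ generated by $\hat R$ and the elements $c_i(1-s_i)$, where $c_i$ is the coefficient of $1-s_i$ in \eqref{eq:T}. The same holds for $\HH_k$, using \eqref{eq:deg}.

(a) If $\nu_i$ and $\nu_{i+1}$ are in different classes then $c_i$ is a unit at $\nu$ and at $s_i\nu$, so $s_ie_\nu\in\hat H$. Let $e$ be the sum of the $e_\nu$ such that the first $k_1$ coordinates of $\nu$ are in the first class, the next $k_2$ in the second, and so on. The shuffles then provide matrix units that make $\hat H$ a matrix algebra over $e\hat He$.

The algebra $e\hat He$ contains the completion $\hat H'$ of $H_{k_1}\otimes\cdots\otimes H_{k_m}$, since the generator $T_0$ of each factor is the conjugate of $T_0$ by a shuffle. Conversely, an element $x\in e\hat He$ involves only elements of the Weyl group $\cW'$ of $\hat H'$. Let $w$ be a longest element that occurs. Expanding $x$ in the basis $\{T_v\}$ shows that the coefficient of $w$ lies in $e\hat R\prod_\alpha c_\alpha$. Here $\alpha$ runs over the positive roots with $w^{-1}\alpha<0$, and the $c_\alpha$ are the $\cW_0$-translates of the $c_i$. If $\alpha$ is not a root of $\cW'$ then $c_\alpha$ is a unit in $e\hat R$. So $w$ can be removed by subtracting a multiple of the basis element of $\hat H'$ indexed by $w$, whose other terms are shorter than $w$. By induction $x\in\hat H'$.

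(b) Identify the completed local rings at $\nu$ and $\log\nu$ by $W_i=\nu_i\exp(w_i-\log\nu_i)$. This is $\cW_0$-equivariant. It makes $W_i-W_{i+1}$, $tW_i-W_{i+1}$, $W_1^2-1$ and $W_1-\xi_j$ unit multiples of $w_i-w_{i+1}$, $w_i+1-w_{i+1}$, $w_1$ and $w_1-\rho_j$. So the completions of $H_k$ and $\HH_k(-\rho_1,\rho_2)$ coincide. Changing the signs or the order of $r_1,r_2$ at most interchanges $r'^2$ and $r''^2$, and this is undone by $x_i\leftrightarrow y_i$, which fixes the $w_i$.
\end{proof}

\section{The tensor space functor}

This section constructs $F_\lambda$ and shows that it is a quotient functor. Let $G=GL(V)$ with $V=\CC^n$, let $\cU$ be the enveloping algebra of $\fg=\fgl_n$, and let $Z$ be its center. Let $B$ be the stabilizer of the standard flag $V_1\subset\cdots\subset V_n=V$.

\subsection{Two Grassmannians}

Let $X=X'\times X''$ be the variety of pairs of subspaces $U',U''\subset V$ of codimensions $c$ and $d$. Fix integers
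\begin{equation}\label{eq:range}
a\ge c-n\quad\hbox{and}\quad b\ge d-n,\qquad\hbox{and put}\qquad \cL=\det(V/U')^a\otimes\det(V/U'')^b.
\end{equation}
Let $\cD_\cL$ be the sheaf of differential operators on $\cL$, and let $\cA=\cA'\otimes\cA''$ be its algebra of global sections. For a $\cD_X$-module $\cM$ put $\Gamma\cM=H^0(X,\cL\otimes\cM)$. This is an $\cA$-module, and hence a $\fg$-module for the diagonal action.

We shall need the boundary of the range \eqref{eq:range}, which the Beilinson-Bernstein theorem does not cover. The following lemma is in the spirit of \cite{MN}.

\begin{lemma}\label{lem:exact}
$H^j(X,\cL\otimes\cM)=0$ for $j>0$ and every quasi-coherent $\cD_X$-module $\cM$.
\end{lemma}

\begin{proof}
By the Leray spectral sequence it is enough to treat $X'$. This is the quotient by $GL_c$ of the set of $c\times n$ matrices $x$ of rank $c$. Pull $\cM$ back to that set, and take its $j$th direct image in the space of all matrices. For $j>0$ this is an equivariant $\cD$-module supported where all the maximal minors $\det x_J$ vanish. The cohomology group is its space of vectors of weight $\det^a$.

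If that space is nonzero, multiplying by minors gives a vector $y\ne0$ of weight $\det^{a+m}$, $m\ge0$, that is killed by all the minors. By the Capelli identity,
$$0=\sum_J\det(\partial_J)\det(x_J)\,y=\prod_{i=0}^{c-1}(a+m+n-i)\,y,$$
which contradicts \eqref{eq:range}.
\end{proof}

\subsection{The centralizer algebra}

Put $\cE=\cA\otimes\End(V^{\otimes k})$ and $\cB=\cE^G$. The diagonal map $\cU\to\cE$ sends $Z$ into the center of $\cB$. Let $\Omega=\sum E_{ij}\otimes E_{ji}$. Write $\Omega_i'$ and $\Omega_i''$ for $\Omega$ placed in $\cA'$ or $\cA''$ and the $i$th copy of $V$.

\begin{prop}\label{prop:fft}
Let $r=(a+c,b+d)$. There is a surjective homomorphism $\HH_k\otimes Z\to\cB$ in which $S_k$ permutes the tensor factors, $x_i\mapsto\Omega_i'-\half(a-c)$ and $y_i\mapsto\Omega_i''-\half(b-d)$.
\end{prop}

\begin{proof}
The action is that of \cite{Da}. The commutation relations in \eqref{eq:rel} follow from the invariance of $\Omega$. Put $\cL'=\det(V/U')^a$. The Casimir element acts by a scalar on the local sections of an irreducible homogeneous bundle. So $\Omega$ acts by $-c$ on the subsheaf $\cL'\otimes U'$ of $\cL'\otimes V$ and by $a$ on the quotient. Hence $(\Omega_i'-a)(\Omega'_i+c)=0$, and likewise for $\Omega''_i$.

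Filter $\cE$ by the order of differential operators. By \cite{BB} and the normality theorem of \cite{KP}, $\mathrm{gr}\,\cA'$ is the coordinate ring of an orbit closure of matrices $\mathbf x$ with $\mathbf x^2=0$. Similarly $\mathrm{gr}\,\cA''$ is the coordinate ring of a variety of matrices $\mathbf y$ with $\mathbf y^2=0$. By the first fundamental theorem of invariant theory \cite{Pc}, $\mathrm{gr}\,\cB$ is generated by $S_k$, by $\mathbf x$ and $\mathbf y$ placed in each tensor factor, and by traces of words in $\mathbf x$ and $\mathbf y$. The only nonzero traces of nonempty words are $\tr(\mathbf{xy})^j=\half\tr(\mathbf x+\mathbf y)^{2j}$. These are symbols of elements of $Z$.
\end{proof}

\subsection{Simple objects}

Let $\cC$ be the category of strongly $B$-equivariant coherent $\cD_X$-modules. The group $B$ has finitely many orbits on $X$, with connected stabilizers (see \cite{MWZ} or Section \ref{sec:canonical}). So objects of $\cC$ have finite length, Hom spaces are finite-dimensional, and there is one simple object for each orbit.

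Let $\lambda\in\ZZ^n$ be \emph{dominant}, meaning that $\lambda_i-i$ is weakly decreasing. Then $M(\lambda)$ is projective in category $\cO$. Let $I_\lambda\subset Z$ be its annihilator, and put $\cB_\lambda=\cB/\cB I_\lambda$. For $\cM\in\cC$ define the $\cB_\lambda$-module
$$F_\lambda(\cM)=\Hom_\fg(M(\lambda),\Gamma\cM\otimes V^{\otimes k}).$$

\begin{thm}\label{thm:functor}
For $\cM\in\cC$, each summand of $\Gamma\cM$ with a fixed generalized central character lies in $\cO$. The functor $F_\lambda$ is exact, with finite-dimensional values. It takes each simple object to an irreducible $\HH_k$-module or to zero, and it gives a bijection from the simple objects with nonzero image to the irreducible $\cB_\lambda$-modules.
\end{thm}

\begin{proof}
The $\fg$-module $\Gamma\cM$ is a rational $B$-module, so it is a union of modules in $\cO$. Let $P\in\cO$ be projective with integral weights. By Lemma \ref{lem:exact}, the functor $\cM\mapsto\Hom_\fg(P,\Gamma\cM\otimes V^{\otimes k})$ is exact. It is represented by the object $\cL^{-1}\otimes\cD_\cL\otimes_\cU(P\otimes V^{*\otimes k})$ of $\cC$, so its values are finite-dimensional. Taking $k=0$ gives the first statement. Taking $P=M(\lambda)$ gives $F_\lambda=\Hom(\cP,-)$ for a projective $\cP\in\cC$.

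Since $\Gamma$ is exact and commutes with direct sums, $\Gamma\cP=\cA\otimes_\cU(M(\lambda)\otimes V^{*\otimes k})$. Hence $\Gamma\cP\otimes V^{\otimes k}\cong\cE\otimes_\cU M(\lambda)$, because both represent $\Hom_\fg(M(\lambda),-)$ on $\cE$-modules. For a $\cU$-bimodule $Y$ whose adjoint action integrates to $G$, consider the natural map
$$Y^G/Y^GI_\lambda\longrightarrow\Hom_\fg(M(\lambda),Y\otimes_\cU M(\lambda)).$$
It is bijective for $Y=E\otimes\cU$ with $E$ a finite-dimensional $G$-module \cite[Theorem 3.5]{BG}. Both sides are right exact in $Y$ and commute with direct sums, so it is always bijective. For $Y=\cE$ this says that $\cB_\lambda\to F_\lambda(\cP)=\End(\cP)^{\mathrm{op}}$ is an isomorphism.

For any projective $\cP$, the functor $\Hom(\cP,-)$ gives a bijection from the simple quotients of $\cP$ to the irreducible $\End(\cP)^{\mathrm{op}}$-modules, and kills the other simple objects. Finally, $\HH_k\to\cB_\lambda$ is surjective by Proposition \ref{prop:fft}.
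\end{proof}

\section{Characters in tensor space}

We now describe the Grothendieck group of $\cC$ and compute $\ch\,F_\lambda$ on it. A \emph{letter} is a pair $\vep=(\vep',\vep'')\in\{\pm1\}^2$, written $\pp$, $\pn$, $\np$ or $\nn$. Letters are added and compared coordinatewise. Put
$$\vep\cdot\delta=\half(\vep'\delta'+\vep''\delta''),\qquad \beta(\vep,\delta)=\begin{cases}\vep'\vep''&\hbox{if $\delta=-\vep$,}\\0&\hbox{otherwise.}\end{cases}$$
The letters are the standard basis of the module $\CC^4=\CC^2\otimes\CC^2$ for $\fso_4=\fsl_2\times\fsl_2$, and $\beta$ is the invariant symmetric form. Let $f'$ and $f''$ be the two lowering operators, which change $\vep'$ and $\vep''$ from $+$ to $-$.

\subsection{The canonical basis of type $D$}\label{sec:canonical}

The link between pairs of Grassmannians and quivers of type $D$ is well known \cite{MWZ,BZ,KiR}. Consider the quiver of type $D_{n+2}$ with arrows $V_1\to\cdots\to V_n$, $U'\to V_n$ and $U''\to V_n$. Let $\fm$ be the positive nilpotent subalgebra of $\fso_{2n+4}$. Its enveloping algebra $U\fm$ is the algebra of constructible functions on isomorphism classes of representations, with product
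$$(\varphi\varphi')(R)=\int_{R'\subset R}\varphi(R')\varphi'(R/R'),$$
where integration is by Euler characteristic. The characteristic functions of the indecomposables form a Chevalley basis of $\fm$ \cite{Lu3,Ri}. The canonical basis, specialized at $q=1$, consists of the stalkwise Euler characteristics of the intersection cohomology complexes of the orbit closures \cite{Lu2}.

The indecomposables with $V_n=0$ span a subalgebra $\fl$. The others have injective arrows and span an ideal $\fu$. They are:
\begin{enumerate}[\quad]
\item $u_i^\vep$, where $\dim V_n=1$ and $\dim V_j$ jumps at $j=i$. Here $U'=0$ if $\vep'=+$ and $U'=V_n$ if $\vep'=-$, and likewise for $U''$.
\item $u_{ij}$ for $i<j$, where $\dim V_n=2$, the jumps are at $i$ and $j$, and $V_i,U',U''$ are distinct lines.
\end{enumerate}
The $u_{ij}$ are central in $\fu$, and
\begin{equation}\label{eq:bracket}
[u_i^\vep,u_j^\delta]=\beta(\vep,\delta)u_{ij},\qquad\hbox{where $u_{ji}=-u_{ij}$ and $u_{ii}=0$.}
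\end{equation}
Indeed, the lines $V_i$, $U'$, $U''$ in $u_{ij}$ give pairs (subobject, quotient) equal to $(u_i^{\pp},u_j^{\nn})$, $(u_j^{\np},u_i^{\pn})$, $(u_j^{\pn},u_i^{\np})$. The other lines form a set of Euler characteristic $-1$ and give $(u_j^{\pp},u_i^{\nn})$.

Restriction to representations with injective arrows has kernel $\fl\,U\fm$, which is spanned by canonical basis elements. The quotient is $U\fu$. Let $K$ be the weight space of $U\fu$ with $\dim V_i=i$, $\dim U'=n-c$ and $\dim U''=n-d$. This is the space of $B$-invariant functions on $X$. Taking the stalkwise Euler characteristic of the de Rham complex, normalized by $[\cO_X]=1$, identifies $K$ with $\CC\otimes K_0(\cC)$. Up to sign, the classes of the simple objects are the canonical basis elements that are nonzero in $K$.

A \emph{diagram} $\sigma$ is a partition of $\{1,\dots,n\}$ into pairs, called \emph{arcs}, and singletons, with a letter $\vep_i$ on each singleton $i$, such that $\sum\vep_i=(2c-n,2d-n)$. Write $\sigma(i)$ for the partner of $i$, with $\sigma(i)=i$ for a singleton. The elements
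$$E_\sigma=\prod_{\text{arcs }i<j}u_{ij}\prod_{\text{singletons }i}u_i^{\vep_i},\qquad\hbox{with the second product in increasing order of $i$,}$$
form a basis of $K$.

Choose generic reals $\eta_1>\cdots>\eta_n$ and a small $s>0$. Give $u_i^\vep$ the slope $\eta_i-s(2\vep'+\vep'')$ and $u_{ij}$ the slope $\half(\eta_i+\eta_j)$. The slope is $\ell/\dim V_n$ for a linear form $\ell$ that is positive on the roots of $\fl$. So there is a convex order that starts with the roots of $\fl$ and continues by decreasing slope. Up to sign, the $E_\sigma$ are elements of the corresponding PBW basis at $q=1$. Write $\tau<\sigma$ if the first root that occurs in exactly one of $E_\tau,E_\sigma$ occurs in $E_\tau$.

For every convex order, the canonical basis is unitriangular in the PBW basis for both lexicographic orders, the one starting from the first root and the one starting from the last \cite{Lu2}, \cite[\S5]{Ti}. So the canonical basis of $K$ is indexed by diagrams:
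\begin{equation}\label{eq:canonical}
C_\sigma=\sum_{\tau\le\sigma}p_{\tau\sigma}E_\tau,\qquad p_{\tau\sigma}\in\ZZ,\quad p_{\sigma\sigma}=\pm1.
\end{equation}
The $p_{\tau\sigma}$ are computed by the usual recursion from the bar involution. Let $\cM_\sigma\in\cC$ be the simple object with $[\cM_\sigma]=\pm C_\sigma$.

Call a subspace \emph{based} if it is spanned by canonical basis elements. Triangularity has the following consequences.
\begin{enumerate}[(B1)]
\item If a based subspace of $K$ contains a vector whose largest term is $E_\sigma$, then it contains $C_\sigma$.
\item If $\theta$ is a simple root vector, the left ideal $U\fm\,\theta^m$ is based \cite[\S6.1]{Ti}.
\item If a linear form $\ell$ vanishes on no root, the left ideal generated by the root vectors with $\ell<0$ is based. Indeed, these roots form a final segment of a convex order and span a subalgebra, so the ideal is spanned by the PBW monomials that involve one of them.
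\end{enumerate}

By \eqref{eq:bracket}, $S_n$ acts on $K$ by permuting the lower indices. Let $\pi_i=(i,i+1)$, and let $P_i\supset B$ be the corresponding minimal parabolic subgroup. The value of $u^{\vep_1}_{\pi(1)}\cdots u^{\vep_n}_{\pi(n)}$ at $(U',U'')$ is the Euler characteristic of the set of flags in relative position $\pi$ to $V_\bullet$ along which the jumps of $U'$ and $U''$ are given by the $\vep_j$. At the level of Euler characteristics, relative positions compose by the group law of $S_n$. These products span $K$, so
\begin{equation}\label{eq:av}
((1+\pi_i)\varphi)(x)=\int_{P_i/B}\varphi(p^{-1}x)\qquad\hbox{for $\varphi\in K$.}
\end{equation}
In particular $(1+\pi_i)K$ is the space of $P_i$-invariant functions. It is based, being spanned by the functions attached to the closures of the $P_i$-orbits.

\subsection{Fermions}\label{sec:fermions}

From now on $0\le r_1\le r_2$ and $r_j=p_j+\kappa/2$, with $p_j\in\ZZ$ and $\kappa\in\{0,1\}$. Choose
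\begin{equation}\label{eq:choice}
n=2k+p_1+p_2,\quad c=k+p_1+p_2,\quad d=k+p_2,\quad a=\kappa+c-n,\quad b=d-n.
\end{equation}
Then \eqref{eq:range} holds and $(a+c,b+d)=r$. The letters of a diagram have sum $r-o$, where $o=(\kappa,0)$. The elements of $\II=r_1+\half+\ZZ$ are called \emph{heights}. Encode $\mu\in\ZZ^n$ by
$$\bh(\mu)=(h_1,\dots,h_n)\in\II^n,\qquad h_i=\mu_i+n-i+\half(1-\kappa).$$
Thus $\mu$ is dominant exactly when $\bh(\mu)$ is weakly decreasing.

Let $\bV$ have basis $v_h$, $h\in\II$, with the symmetric form such that $(v_h,v_{h'})$ is $1$ if $h+h'=0$ and $0$ otherwise. The Clifford algebra of $\bV\otimes\CC^4$ has generators $\psi^\vep(v)$, linear in $v$, with
$$\psi^\vep(v)\psi^\delta(v')+\psi^\delta(v')\psi^\vep(v)=\beta(\vep,\delta)(v,v').$$
Put $\psi^\vep_h=\psi^\vep(v_h)$. Call $(h,\vep)$ \emph{negative} if $h<0$, or if $h=0$ and $\vep'=+$. The Fock space $\cF$ is generated by a vector $|o\rangle$ that is killed by the negative $\psi_h^\vep$. It has a basis of monomials in the other $\psi_h^\vep$ applied to $|o\rangle$. Such a monomial has \emph{charge} $o+\sum\vep$ and \emph{energy} $\sum h$. In charge $m$ there is a unique monomial of least energy, and that energy is $\half(m\cdot m-o\cdot o)$. For $m=r$ it is
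$$|r\rangle=\prod_{0<h<r_1}\psi_h^{\pn}\prod_{0<h<r_2}\psi_h^{\pp}\,|o\rangle.$$
Let $\langle r|$ be the functional that takes the coefficient of $|r\rangle$.

For $\bv=v^1\otimes\cdots\otimes v^n\in\bV^{\otimes n}$ define a linear map $\Psi(\,\cdot\,;\bv)\colon K\to\cF$ by
$$\Psi(u^{\vep_1}_{\pi(1)}\cdots u^{\vep_n}_{\pi(n)};\bv)=\sgn(\pi)\,\psi^{\vep_1}(v^{\pi(1)})\cdots\psi^{\vep_n}(v^{\pi(n)})|o\rangle.$$
This is well defined. If $\omega_1,\dots,\omega_n$ are generators of an exterior algebra, then $u_i^\vep\mapsto\omega_i\otimes\psi^\vep(v^i)$ and $u_{ij}\mapsto\omega_i\omega_j\otimes(v^i,v^j)$ respect \eqref{eq:bracket}, and $\Psi$ is the coefficient of $\omega_1\cdots\omega_n$ applied to $|o\rangle$. Put $\Phi=\langle r|\Psi$, and extend linearly in $\bv$. Explicitly,
\begin{equation}\label{eq:wick}
\Phi(E_\sigma;\bv)=\sgn(\sigma)\prod_{\text{arcs }i<j}(v^i,v^j)\ \Big\langle r\Big|\prod_{\text{singletons }i}\psi^{\vep_i}(v^i)\Big|o\Big\rangle,
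\end{equation}
where $\sgn(\sigma)$ is the sign of the permutation that lists the arcs and then the singletons in increasing order.

\subsection{The character formula}

For $p\in r_1+\ZZ$ let $e_p$ send $v_{p+\frac12}$ to $v_{p-\frac12}$ and kill the other basis vectors. It acts on $\bV^{\otimes n}$ as a derivation. Let $\lambda$ be dominant, let $\bh=\bh(\lambda)$, and put $v_\bh=v_{h_1}\otimes\cdots\otimes v_{h_n}$. For $\varphi\in K$ define
\begin{equation}\label{eq:ch}
\ch(\varphi)=\sum_{\nu\in(r_1+\ZZ)^k}\Phi(\varphi;e_{\nu_1}\cdots e_{\nu_k}v_\bh)\,[\nu].
\end{equation}

\begin{thm}\label{thm:char}
For $\cM\in\cC$ we have $\ch\,F_\lambda(\cM)=\pm\ch([\cM])$, with a sign that does not depend on $\cM$.
\end{thm}

\begin{proof}
For a rational $B$-module $Y$ put $\phi(Y,\mu)=\sum_j(-1)^j\dim\mathrm{Ext}_B^j(\CC_\mu,Y)$, when this is finite. For $Y\in\cO$ it is the coefficient of $[M(\mu)]$ in $[Y]$, and it equals $\dim\Hom(M(\mu),Y)$ if $\mu$ is dominant. It only involves the summand of $Y$ with the central character of $M(\mu)$. By Theorem \ref{thm:functor}, taking $Y=\Gamma\cM$ defines a linear function $\phi(\,\cdot\,,\mu)$ on $K$.

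The module $M(\mu)\otimes V$ is filtered by the Verma modules obtained by raising one $\mu_i$ by $1$, and $\Omega$ acts on these by $\mu_i+1-i$. The element $w_j$ acts as $\Omega$ between the $j$th copy of $V$ and all the factors to its left, minus $\half(a-c+b-d)=\kappa/2-n$. So $w_j$ has eigenvalue $p$ when the $j$th step raises a height from $p-\half$ to $p+\half$. It therefore suffices to show that, with a fixed sign,
\begin{equation}\label{eq:phi}
\phi(\varphi,\mu)=\pm\Phi(\varphi;v_{\bh(\mu)})\qquad\hbox{for all $\varphi\in K$ and $\mu\in\ZZ^n$.}
\end{equation}
The products $u_1^{\vep_1}\cdots u_n^{\vep_n}$ generate $K$ under $S_n$. We check \eqref{eq:phi} on them and then compare the actions of $S_n$.

\paragraph{Products of Schubert cells.} The function $\varphi=u_1^{\vep_1}\cdots u_n^{\vep_n}$ is the characteristic function of a product of two Schubert cells. It equals $(-1)^{\mathrm{codim}}$ times the class of the local cohomology module of that product. Let $J=\{i\mid\vep_i'=+\}$. Computing in the affine chart around the cell, the factor $X'$ contributes to the character of the sections, sign included,
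$$\prod_{i\in J}z_i^a\prod_{i\in J,\,j\notin J}(1-z_j/z_i)^{-1},$$
expanded in the region $|z_1|\gg\cdots\gg|z_n|$. The factor $X''$ is similar. Multiplying by the Weyl denominator and using \eqref{eq:choice} gives
\begin{equation}\label{eq:product}
\sum_\mu\phi(\varphi,\mu)\prod_iz_i^{h_i-\frac12}=(-1)^{\mathrm{inv}}\prod_iz_i^{\vep_i\cdot o}\prod_{i<j}(z_i-z_j)^{\vep_i\cdot\vep_j},
\end{equation}
where $(h_i)=\bh(\mu)$ and $\mathrm{inv}=\#\{i<j\mid\vep_i'<\vep_j'\}+\#\{i<j\mid\vep_i''<\vep_j''\}$.

Put $\psi^\vep[z]=\sum_h\psi^\vep_hz^{h-\frac12}$. Apply the boson-fermion correspondence \cite[Lecture 5]{KR} to the two pairs of fields $\psi^{\pp},\psi^{\nn}$ and $\psi^{\pn},\psi^{\np}$. It shows that $\langle r|\psi^{\vep_1}[z_1]\cdots\psi^{\vep_n}[z_n]|o\rangle$ is the product in \eqref{eq:product}, with some sign in place of $(-1)^{\mathrm{inv}}$. This sign obeys two rules. Interchanging adjacent letters changes it exactly when $\vep_i\cdot\vep_{i+1}=0$, since the fields anticommute. Replacing an adjacent pair $\pp,\nn$ by $\pn,\np$ changes it, since the residue at $z_i=z_{i+1}$ is $\beta(\vep_i,\vep_{i+1})$ times the matrix coefficient of the remaining fields. The sign $(-1)^{\mathrm{inv}}$ obeys the same rules, and these moves connect all words with a given sum. This proves \eqref{eq:phi} for such $\varphi$.

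\paragraph{The action of $S_n$.} By definition $\Phi(\pi_i\varphi;\bv)=-\Phi(\varphi;\pi_i\bv)$. Let $\pi_i\cdot\mu$ be the weight obtained by interchanging $h_i$ and $h_{i+1}$. We must show that
\begin{equation}\label{eq:bott}
\phi((1+\pi_i)\varphi,\mu)=\phi(\varphi,\mu)-\phi(\varphi,\pi_i\cdot\mu).
\end{equation}
Let $\varphi=[\cM]$ and $Y=\Gamma\cM$. Let $\cN$ be the $\cD$-module induced by $\cM$ on $P_i\times_BX\cong\PP^1\times X$. By \eqref{eq:av}, $(1+\pi_i)\varphi$ is the class of the direct image to $X$ of the relative de Rham complex $\cN\to\cN\otimes\Omega^1_{\PP^1}$, placed in degrees $0$ and $1$. The cohomology modules of this direct image are $P_i$-equivariant. So by Bott's theorem the left side of \eqref{eq:bott} changes sign under $\mu\mapsto\pi_i\cdot\mu$, as does the right side. We may thus assume that $\mu_i\ge\mu_{i+1}$.

After twisting by $\cL$, the two terms of the complex have derived global sections $R\,\Ind_B^{P_i}Y$ and $R\,\Ind_B^{P_i}(Y\otimes\CC_\alpha)$, by Lemma \ref{lem:exact}. Here $\alpha$ is the $i$th simple root. Let $L$ be the irreducible $P_i$-module of highest weight $\mu$. For a rational $B$-module $Y_1$,
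$$R\Hom_B(\CC_\mu,R\,\Ind_B^{P_i}Y_1)=R\Hom_{P_i}(L,R\,\Ind_B^{P_i}Y_1)=R\Hom_B(L,Y_1).$$
So the left side of \eqref{eq:bott} is the sum of $\phi(Y,\mu')-\phi(Y,\mu'-\alpha)$ over the weights $\mu'$ of $L$. This sum telescopes to the right side.
\end{proof}

\section{The irreducible representations}

In this section we determine when $F_\lambda(\cM_\sigma)$ is nonzero and show that every irreducible module arises. Fix an integral triple $(r_1,r_2,\gamma)$ and keep the choice \eqref{eq:choice}. Let $\bh=(h_1\ge\cdots\ge h_n)$ be the multiset consisting of
\begin{equation}\label{eq:h}
\half\pm\gamma_1,\ \dots,\ \half\pm\gamma_k,\qquad\hbox{the heights in $(0,r_1)$,}\qquad\hbox{and the heights in $(0,r_2)$.}
\end{equation}
Let $\lambda=\lambda(\gamma)$ be the dominant weight with $\bh(\lambda)=\bh$.

Choose a height $h_{\max}\ge k+\max|h_i|$, and from now on keep only the $v_h$ with $|h|\le h_{\max}$. This does not affect \eqref{eq:ch}, and it makes $\bV$ and $\cF$ finite-dimensional. The spin representation gives commuting actions of $\fso(\bV)$ and $\fso_4$ on $\cF$. The $\fso_4$-weight of a monomial is its charge, $\fso_4$ preserves energy, and $|o\rangle$ is a highest weight vector. Write $L(m)$ for the irreducible $\fso_4$-module of highest weight $m$.

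\subsection{Admissible diagrams}

A diagram $\sigma$ is \emph{admissible} if the following conditions hold.
\begin{enumerate}[\quad(A1)]
\item If $h_i=h_{i+1}$ then $\sigma(i)<\sigma(i+1)$. If moreover $i$ and $i+1$ are singletons, then $\vep_i\not\ge\vep_{i+1}$.
\item Every arc $\{i,j\}$ has $h_i+h_j\ge0$. If $i$ is the last singleton, then $(h_i,\vep_i)$ is not negative.
\item For every $j$, both coordinates of $o+\sum_{i\ge j}\vep_i$ are nonnegative, the sum being over singletons.
\end{enumerate}

Let $\bm$ be a multiset of nonnegative heights, with multiplicities $m_h$, in which $0$ occurs $e\le1$ times. Put
$$Y(\bm)=\Big(\bigotimes_{h>0}\Lambda^{m_h}\CC^4\Big)\otimes R_e,\qquad\hbox{where $R_0=L(o)$ and $R_1=L(0,1)$.}$$
A \emph{splitting} of $\bh$ is an expression of the multiset $\bh$ as the union of such an $\bm$ and a multiset of unordered pairs $\{h,h'\}$ with $h+h'\ge0$. The pairs may have $h=h'$.

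\begin{lemma}\label{lem:count}
The number of admissible diagrams is the sum, over all splittings of $\bh$, of the multiplicity of $L(r)$ in $Y(\bm)$.
\end{lemma}

\begin{proof}
The first part of (A1) says that $\sigma$ is increasing on each interval of equal heights. So no arc joins equal heights, and the singletons of one height are consecutive. Such a diagram is equivalent to the multiset of pairs of heights joined by its arcs, together with the word formed by its letters at each height. By (A2), the singletons have nonnegative heights.

By the second part of (A1), the word at one height consists of an optional $\nn$, then an alternating word in $\pn$ and $\np$, then an optional $\pp$. These words are the type $D_2$ columns of \cite{KN}, without a bound on the length. Use the tensor product rule for crystals in which the highest weight words are those whose final segments all have dominant sums. The pairs $\vep\ge\delta$ form a connected component of the tensor square of the crystal of $\CC^4$. So the columns of length $m$, being the words that avoid these pairs, form a subcrystal. Counting columns by weight shows that its character is that of $\bigoplus_{j\ge0}\Lambda^{m-2j}\CC^4$.

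Height $0$ occurs only if $o=(1,0)$. There (A1)--(A3) force the column to read $\np,\pn,\np,\dots$ from the right. If it has length $2j+e$, the partial sum in (A3) at its left end is the highest weight of $R_e$.

By the tensor product rule, the number of choices of the other columns that satisfy (A3) and have the correct sum is the multiplicity of $L(r)$ in the tensor product of their characters with $R_e$. At each height $h$, record the integer $j$ as $j$ pairs $\{h,h\}$. This gives the stated sum.
\end{proof}

\subsection{Vanishing}

Let $\bN\subset GL(\bV)$ be the group of $g$ such that $gv_h-v_h$ lies in the span of the $v_{h'}$ with $h'<h$. Its Lie algebra is generated by the $e_p$. Let $\bar\cF$ be the part of charge $r$ in $\cF/(f'\cF+f''\cF)$, which is the multiplicity space of $L(r)$ in $\cF$. Define
$$\bar\Psi\colon K\to\{\hbox{functions }\bN\to\bar\cF\},\qquad\bar\Psi(\varphi)(g)=\Psi(\varphi;gv_\bh)\ \bmod\ f'\cF+f''\cF.$$
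The least energy in charges $r+(2,0)$ and $r+(0,2)$ exceeds that of $|r\rangle$. So $\langle r|f'=\langle r|f''=0$, and $\langle r|$ is defined on $\bar\cF$. Since $\sum h_i$ exceeds the energy of $|r\rangle$ by $k$, only monomials of degree $k$ in the $e_p$ contribute to $\Phi(\varphi;gv_\bh)$. Therefore
\begin{equation}\label{eq:chzero}
\ch(\varphi)=0\qquad\hbox{if and only if}\qquad\langle r|\bar\Psi(\varphi)(g)=0\quad\hbox{for all $g\in\bN$.}
\end{equation}

\begin{prop}\label{prop:vanish}
If $\sigma$ is not admissible then $\bar\Psi(C_\sigma)=0$.
\end{prop}

\begin{proof}
For each condition we give a based subspace of $\ker\bar\Psi$ that contains a vector with largest term $E_\sigma$ whenever $\sigma$ violates the condition. The result then follows from (B1).

\paragraph{Condition (A1).} If $h_i=h_{i+1}$ then $\pi_i$ fixes $gv_\bh$, so the based subspace $(1+\pi_i)K$ lies in $\ker\bar\Psi$. Suppose first that $\sigma(i)>\sigma(i+1)$ and that $\{i,i+1\}$ is not an arc. Then $(1+\pi_i)E_\sigma=E_\sigma+E_\tau$, where $\tau$ is $\sigma$ with $i$ and $i+1$ interchanged. Of the four roots in which they differ, the one of largest slope is the root of $\tau$ involving $i$. So $\tau<\sigma$.

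In the other cases, consider the diagrams that agree with $\sigma$ away from $i$ and $i+1$. Write $E_{\vep,\delta}$ for the one with letters $\vep,\delta$ at $i,i+1$, and $E_\frown$ for the one with an arc there. By \eqref{eq:bracket},
$$(1+\pi_i)E_{\vep,\delta}=E_{\vep,\delta}+E_{\delta,\vep}-\beta(\vep,\delta)E_\frown.$$
If $\delta=-\vep$, the largest term is $E_\frown$. If $\vep\ge\delta$ and $\delta\ne-\vep$, it is $E_{\vep,\delta}$. In $(1+\pi_i)(E_{\pp,\nn}+E_{\pn,\np})$ the arcs cancel, and the largest term is $E_{\pp,\nn}$. This covers all violations of (A1).

\paragraph{Condition (A2).} For small $s>0$, take the linear form $\ell$ with
$$\ell(u_i^\vep)=h_i-s\vep'+s^2(n+1-i)-s^3\vep''.$$
It is positive on the roots of $\fl$. It is negative exactly on the $u_i^\vep$ with $(h_i,\vep)$ negative and the $u_{ij}$ with $h_i+h_j<0$. By (B3), the left ideal of $U\fu$ generated by these elements meets $K$ in a based subspace. This subspace contains $E_\sigma$ if $\sigma$ violates (A2). It lies in $\ker\bar\Psi$, because $\psi^\vep(gv_h)|o\rangle=0$ for negative $(h,\vep)$ and $(gv_h,gv_{h'})=0$ for $h+h'<0$.

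\paragraph{Condition (A3).} Let $\theta'$ be the simple root vector at the vertex $U'$. Right multiplication by $\theta'$ induces on $U\fm/\fl\,U\fm=U\fu$ the derivation $D=[\,\cdot\,,\theta']$. It acts on letters as $f'$ and kills the $u_{ij}$. By (B2), $K\cap\mathrm{im}\,D^{\kappa+1}$ is based. Under $\Psi$, the derivation $D$ becomes $\mathrm{ad}\,f'$ on the Clifford algebra. Since $f'^{\,\kappa+1}|o\rangle=0$, we have $((\mathrm{ad}\,f')^{\kappa+1}x)|o\rangle\in f'\cF$ for all $x$. So this subspace lies in $\ker\bar\Psi$.

Suppose that $\sum_{i\ge j}\vep_i'\le-(\kappa+1)$. The diagrams with the same arcs and the same $\vep_i''$ as $\sigma$ span a tensor power of $\CC^2$, on which $D$ is the lowering operator. Write $E_\sigma=x\otimes y$, where $y$ consists of the factors with $i\ge j$. The weight of $y$ is at most $-(\kappa+1)$, so $y=D^{\kappa+1}y_1$ for some $y_1$. Then $D^{\kappa+1}(x\otimes y_1)$ is $E_\sigma$ plus terms in which some signs of $x$ have been changed from $+$ to $-$. Those terms are smaller than $\sigma$. The second coordinate is treated in the same way, with $U''$, $f''$ and exponent $1$.
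\end{proof}

\subsection{Nonvanishing}

\begin{prop}\label{prop:indep}
The functions $\bar\Psi(C_\sigma)$, for $\sigma$ admissible, are linearly independent.
\end{prop}

\begin{proof}
By Proposition \ref{prop:vanish}, it suffices to show that the rank of $\bar\Psi$ is at least the number in Lemma \ref{lem:count}.

Let $\cF_0\subset\cF$ be the subspace of energy $0$. It is $R_0$ if $\kappa=0$ and $R_0\oplus R_1$ if $\kappa=1$, with highest weight vectors $y_0=|o\rangle$ and $y_1=\psi_0^{\np}|o\rangle$. Let $\bV_{>0}$ be spanned by the $v_h$ with $h>0$. For $g\in\bN$ define
$$\alpha_g\colon\ \bigoplus_\bm Y(\bm)=\Lambda(\bV_{>0}\otimes\CC^4)\otimes\cF_0\longrightarrow\cF$$
by sending a wedge product of vectors $v\otimes\vep$ to the antisymmetrized product of the $\psi^\vep(gv)$, and applying this to the vector in $\cF_0$. The map $\alpha_g$ commutes with $\fso_4$. It is bijective, since $\alpha_1$ is bijective and $\alpha_g-\alpha_1$ lowers energy.

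Modulo the images of $f'$ and $f''$, the module $Y(\bm)$ is spanned by vectors whose last tensor factor is $y_e$. For each $\bm$, choose such vectors $y$ of charge $r$ that give a basis of the multiplicity space of $L(r)$. For every $g$, all the chosen $\alpha_g(y)$ are linearly independent in $\bar\cF$. For a splitting of $\bh$ and a chosen $y\in Y(\bm)$, consider the function
\begin{equation}\label{eq:family}
g\longmapsto\prod_{\text{pairs }\{h,h'\}}(gv_h,gv_{h'})\ \alpha_g(y).
\end{equation}
It is in the image of $\bar\Psi$. Indeed, $y_1=\psi^{\np}(gv_0)|o\rangle$ and each $(gv_h,gv_{h'})$ is an anticommutator. So \eqref{eq:family} is a combination, with constant coefficients, of products of the $\psi^\vep(gv_{h_i})$, one for each $i$, applied to $|o\rangle$.

It remains to see that, for fixed $\bm$, the scalar factors in \eqref{eq:family} are linearly independent. The function $(gv_h,gv_{h'})$ equals $1$ if $h+h'=0$. Those with $h\ge h'$ and $h+h'>0$ are algebraically independent, because their differentials at $g=1$ are linearly independent. The pairs with sum $0$ in a splitting are determined by $\bm$ and the other pairs. So distinct splittings with the same $\bm$ give distinct monomials in algebraically independent functions.
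\end{proof}

We use skew Howe duality in the following form \cite{Ho}. Let $Q_1$ and $Q_2$ be quadratic spaces, with $Q_2^+$ a Lagrangian subspace of the even-dimensional space $Q_2$. On the spin module $\Lambda(Q_1\otimes Q_2^+)$, the group $O(Q_1)$ and the Lie algebra $\fso(Q_2)$ generate each other's commutants.

\begin{prop}\label{prop:nonzero}
If $\sigma$ is admissible then $\ch(C_\sigma)\ne0$.
\end{prop}

\begin{proof}
If $\kappa=1$, take $(Q_1,Q_2)=(\bV,\CC^4)$. Then $\bar\cF$ is irreducible under $O(\bV)$, and hence under $\fso(\bV)$, since $\dim\bV$ is odd. If $\kappa=0$, take $(Q_1,Q_2)=(\CC^4,\bV)$. If $r_1\ne0$ then $r'\ne r''$, so $L(r)$ induces irreducibly to $O_4$, and again $\bar\cF$ is irreducible under $\fso(\bV)$. In these cases put $\varphi=C_\sigma$ and $\bar\cF^+=\bar\cF$.

If $r_1=0$, let $\iota\in O_4$ interchange $\vep'$ and $\vep''$. The two eigenspaces of $\iota$ on $\bar\cF$ are the multiplicity spaces of the two extensions of $L(r)$ to $O_4$. So the fixed space $\bar\cF^+$, which contains $|r\rangle$, is irreducible under $\fso(\bV)$. Now $c=d$, and $\iota$ also acts on $K$, by interchanging $U'$ and $U''$. It permutes the canonical basis and commutes with $\bar\Psi$, and $\ch\circ\iota=\ch$. By Propositions \ref{prop:vanish} and \ref{prop:indep}, $\iota C_\sigma$ is again indexed by an admissible diagram. Put $\varphi=C_\sigma+\iota C_\sigma$, so that $\ch(\varphi)=2\,\ch(C_\sigma)$.

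In all cases, Proposition \ref{prop:indep} gives $g\in\bN$ with $0\ne\bar\Psi(\varphi)(g)\in\bar\cF^+$. The group $\bN\cap SO(\bV)$ is a maximal unipotent subgroup of $SO(\bV)$. It acts on $\cF$, and its Lie algebra lowers energy. So it fixes $|o\rangle$, and $|r\rangle$ is the lowest weight vector of the irreducible module $\bar\cF^+$. Hence some $g'\in\bN\cap SO(\bV)$ satisfies
$$0\ne\langle r|\,g'\,\bar\Psi(\varphi)(g)=\langle r|\bar\Psi(\varphi)(g'g).$$
By \eqref{eq:chzero}, $\ch(\varphi)\ne0$.
\end{proof}

\subsection{Classification and characters}

\begin{thm}\label{thm:main}
Let $(r_1,r_2,\gamma)$ be integral. Choose $X$ and $\cL$ by \eqref{eq:choice} and $\lambda$ by \eqref{eq:h}, and put $L_\sigma=F_\lambda(\cM_\sigma)$.
\begin{enumerate}[(a)]
\item $L_\sigma\ne0$ if and only if $\sigma$ is admissible.
\item The map $\sigma\mapsto L_\sigma$ is a bijection from the admissible diagrams to the irreducible $\HH_k(r_1,r_2)$-modules in the block of $\gamma$.
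\item With $p_{\tau\sigma}$ as in \eqref{eq:canonical} and $\Phi$ as in \eqref{eq:wick},
$$\dim(L_\sigma)_\nu^{\mathrm{gen}}=\Big|\sum_{\tau\le\sigma}p_{\tau\sigma}\,\Phi(E_\tau;e_{\nu_1}\cdots e_{\nu_k}v_\bh)\Big|.$$
\end{enumerate}
\end{thm}

\begin{proof}
Part (c) is Theorem \ref{thm:char}. Part (a) follows from that theorem, \eqref{eq:chzero}, and Propositions \ref{prop:vanish} and \ref{prop:nonzero}. By Theorem \ref{thm:functor}, the nonzero $L_\sigma$ are irreducible and pairwise nonisomorphic.

We next check that they lie in the block of $\gamma$. For a multiset of heights $\bh'$ put $\Delta(\bh')=\sum_i(z^{h'_i}-z^{-h'_i})$. Let $\bh^0$ be the multiset of heights occurring in $|r\rangle$. If $\Phi(\varphi;v_{\bh'})\ne0$ then $\Delta(\bh')=\Delta(\bh^0)$, since only opposite heights can cancel in \eqref{eq:wick}. Lowering a height from $p+\half$ to $p-\half$ subtracts $(z^{\frac12}-z^{-\frac12})(z^p+z^{-p})$ from $\Delta$. So every weight $\nu$ of $L_\sigma$ satisfies
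$$(z^{\frac12}-z^{-\frac12})\sum_i(z^{\nu_i}+z^{-\nu_i})=\Delta(\bh)-\Delta(\bh^0)=(z^{\frac12}-z^{-\frac12})\sum_i(z^{\gamma_i}+z^{-\gamma_i}),$$
and hence $\nu\in\cW_0\gamma$.

It remains to show that every irreducible module in the block is a $\cB_\lambda$-module. For this we vary $\gamma$, noting that $\cB$ does not depend on it. An element $z\in Z$ acts on $M(\lambda(\gamma))$ by a symmetric polynomial in the heights \eqref{eq:h}. This is a $\cW_0$-invariant polynomial $\zeta(z)$ in $\gamma$. Regarding $\zeta(z)$ as a central element of $\HH_k$, we get a homomorphism
$$\zeta\colon\HH_k\otimes Z\to\HH_k,\qquad x\otimes z\mapsto x\,\zeta(z),$$
and $\HH_k\otimes Z$ acts through $\zeta$ on each $L_\sigma$.

Every $\gamma$ has an admissible diagram. To see this, apply Lemma \ref{lem:count} to the splitting with pairs $\{\half+\gamma_i,\half-\gamma_i\}$ and $\bm=\bh^0$, for which $|r\rangle$ is a highest weight vector in $Y(\bm)$.

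Let $\Sigma$ be the set of $\gamma\in(r_1+\ZZ)^k$ such that the coefficients of $1-s_i$ in \eqref{eq:deg} have no zero or pole on $\cW_0\gamma$. This set is Zariski dense in $\CC^k$. Let $I_\gamma\subset\CC[w]^{\cW_0}$ be the maximal ideal of $\gamma\in\Sigma$. The orbit of $\gamma$ is free, so $\HH_k/I_\gamma\HH_k$ is the crossed product of $\cW_0$ with the functions on that orbit, a matrix algebra. It therefore acts faithfully on a nonzero $L_\sigma$.

Let $J$ be the kernel of $\HH_k\otimes Z\to\cB$. Since $J$ kills $L_\sigma$, we get $\zeta(J)\subset I_\gamma\HH_k$ for all $\gamma\in\Sigma$. As $\HH_k$ is free over $\CC[w]$, it follows that $\zeta(J)=0$. So $\zeta$ factors through $\cB$, by Proposition \ref{prop:fft}.

Now return to the given $\gamma$. An irreducible module in its block becomes an irreducible $\cB$-module through $\zeta$, and it is killed by $I_\lambda$. By Theorem \ref{thm:functor} it is isomorphic to some $L_\sigma$.
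\end{proof}

Combining this theorem with Proposition \ref{prop:red} gives the result for $H_k$.

\begin{cor}\label{cor:main}
Assume that $t$ is not a root of unity, and let $t_0,t_k\in\CC^\times$ and $\gamma\in(\CC^\times)^k$ be arbitrary. Split $\gamma$ into classes $\gamma^{(1)},\dots,\gamma^{(m)}$, and attach an integral triple to each as in Section 2.3. The irreducible $H_k$-modules in the block of $\gamma$ are in bijection with the sequences $(\sigma_1,\dots,\sigma_m)$, where $\sigma_j$ is an admissible diagram for the $j$th triple. The character of the module indexed by $(\sigma_1,\dots,\sigma_m)$ is the shuffle product of the characters of the $L_{\sigma_j}$ given in Theorem \ref{thm:main}(c), each transported back by $\log$.
\end{cor}

\begin{example}\label{ex:one}
Let $k=1$ and $r_1=r_2=0$. Then $X=\PP^1\times\PP^1$, $\cL=\cO(-1,-1)$ and $\bh=(\half+\gamma,\half-\gamma)$ for $\gamma\ge0$. There are five diagrams. The canonical basis element of the arc is the characteristic function of the diagonal,
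$$C_\frown=-E_\frown+E_{\pp,\nn}+E_{\nn,\pp}.$$
If $\gamma>0$, the arc is the only admissible diagram, and $\ch(C_\frown)=-[\gamma]-[-\gamma]$. So the irreducible module is two-dimensional, and it comes from a $\cD$-module that is not an external tensor product. If $\gamma=0$, then $\ch(C_\frown)=(-2+1+1)[0]=0$. The only admissible diagram now has letters $\nn,\pp$. It corresponds to the $B$-fixed point and gives a one-dimensional module.
\end{example}

\begin{example}
Let $k=2$, $(r_1,r_2)=(1,2)$ and $\gamma=(1,2)$. This describes a block of $H_2$ with $t_0=-t$ and $t_k=-t^3$. Here $n=7$ and
$$\bh=(\tfrac52,\tfrac32,\tfrac32,\tfrac12,\tfrac12,-\tfrac12,-\tfrac32).$$
There are six admissible diagrams:
$$\begin{array}{c|c|l}
\hbox{arcs}&\hbox{singletons}&\hbox{letters}\\\hline
\{1,7\},\{3,6\}&2,4,5&(\pp,\pn,\pp)\\
\{1,7\},\{5,6\}&2,3,4&(\pn,\pp,\pp)\\
\{1,6\},\{3,7\}&2,4,5&(\pp,\pn,\pp)\\
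\{2,6\},\{3,7\}&1,4,5&(\pp,\pn,\pp)\\
\{3,7\},\{5,6\}&1,2,4&(\pp,\pn,\pp)\ \hbox{ or }\ (\pn,\pp,\pp)
\end{array}$$
This can be checked directly, since the orbit of $\gamma$ is free. The intertwining operators fail to be invertible across three of the four reflecting lines, and those lines cut the plane into six local regions in the sense of \cite{DR}. The example in the introduction of \cite{Kt}, with six irreducible modules and eight orbits, is of the same kind.
\end{example}

\end{document}
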